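\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\Dc}{{\mathcal D}}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\dem}{\noindent{\bf Proof\ }}

\title{On the critical function of the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\sc Abstract}\end{center}
\begin{quote}
{\footnotesize An invariant circle of the standard map persists for all small values of the parameter if and only if its rotation number is a Brjuno number.}
\end{quote}

\begin{center}{\sc Keywords}\end{center}
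\begin{quote}
{\footnotesize Brjuno function, Standard map, Invariant circles, Splitting of separatrices}
\end{quote}

Let $\omega$ be an irrational number with convergents $p_n/q_n$, and put
\[
b_n=\frac{\log q_{n+1}}{q_n},\qquad \alpha=2\pi\omega .
\]
The Brjuno function $\Phi(\omega)$ is finite exactly when $\sum b_n$ converges, and $\omega$ is then a \emph{Brjuno number}.

The standard map $T_k$ acts on the pairs $(x_n,x_n-x_{n-1})$ of the cylinder $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$ through
\[
x_{n+1}-2x_n+x_{n-1}=-2k\sin x_n .
\]
Up to a translation of $x$, this is Chirikov's map with parameter $2k$. An \emph{invariant circle} is an invariant, homotopically nontrivial, simple closed curve. By Birkhoff's theorem it is a Lipschitz graph, and we assume no further regularity. The \emph{critical function} $k_c(\omega)$ is the supremum of the $k_0\ge0$ such that $T_k$ has an invariant circle of rotation number $\omega$ for every $k\in[0,k_0]$.

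\smallskip

Balazard and Martin \cite{BM} proved that $\Phi$ is minimal at the golden section. The dynamical interest of such a statement comes from the expectation that $\Phi$ measures the fragility of quasi-periodic motions. For quadratic Siegel discs this is a theorem of Yoccoz \cite{Y}. For the standard map, Davie \cite{D} and Berretti and Gentile \cite{BG} proved that the Lindstedt series converges for small $k$ if and only if $\omega$ is a Brjuno number. In particular $k_c(\omega)>0$ in that case. As Gentile points out \cite{G}, divergence of the series does not exclude circles, even analytic ones, which fail to depend analytically on $k$. The relation between $k_c$ and $\Phi$ has been studied numerically \cite{MS,BG2}. The destruction theorems of Mather \cite{M} and Forni \cite{F} use perturbations built for the purpose (cf.\ also \cite{B}). The following theorem is the analogue of Yoccoz's criterion for the standard family.

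\begin{theo}
We have $k_c(\omega)>0$ if and only if $\omega$ is a Brjuno number. Thus, if $\omega$ is not a Brjuno number, there are arbitrarily small $k>0$ for which $T_k$ has no invariant circle of rotation number $\omega$.
\end{theo}

From now on $\sum b_n=\infty$. We prove the second assertion by means of nine propositions.

Propositions 1 and 2 construct normal forms for complex $k$, on strips which shrink at each strong resonance. Proposition 3 shows that these strips are nearly optimal close to $k=0$, where a positivity property is available. Propositions 4 to 6 show that the separatrices of a resonance split enough to destroy the circle, provided that $k$ is joined to $0$ by a chain of discs on which the first resonant harmonic dominates. Propositions 7 to 9 construct such a chain.

Several ideas are borrowed. The Newton scheme is a Lagrangian one, as in \cite{LM}, with R\"ussmann's truncation. The use of positive coefficients is Davie's \cite{D}, and potential theory in a parameter is used in \cite{Y,PM}. The reduction of the splitting to the semi-standard map goes back, for the main resonance, to Lazutkin \cite{L} (cf.\ \cite{S,Ge}). The approximate integrals come from the interpolation method of Gelfreich and Vieiro \cite{GV}. The penalization in Proposition 9 is a variant of Ekeland's principle.

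The letter $C$ denotes constants which may change from line to line. They are absolute, except in Proposition 3 and in bounds on $C_j$ and $f_q$, where they may depend on $\omega$. All the denominators considered are large.

\medskip

The map $T_k$ is generated by $\Lc_k(x,x')=\frac12(x'-x)^2+k(\cos x+\cos x')$. A Lagrangian $\Lc(\theta,\theta')$ generates the map $(\theta,I)\mapsto(\theta',I')$ given by $I=-\partial_1\Lc$, $I'=\partial_2\Lc$. Put $\vartheta=(\theta+\theta')/2$ and $\xi=\theta'-\theta-\alpha$. We say that $\Lc$ is of \emph{type} $(\sigma,r,\eta)$ if it is holomorphic for $|\Im\vartheta|<\sigma$, $|\xi|<r$, even and $2\pi$-periodic in $\vartheta$, and
\[
\Lc=V(\vartheta)+U(\vartheta)\xi+a(\vartheta,\xi)\xi^2,\qquad |V|\le\eta^2,\quad |U|\le\eta,\quad |a-\tfrac12|\le\tfrac1{10}.
\]
We write $a_0=a(\cdot,0)$, and $K$ for any quantity $r^{-C}$.

We allow odd substitutions $\theta\mapsto\theta+g(\theta)$, and the addition of $S(\theta')-S(\theta)$ ($S$ odd), of constants and of multiples of $\xi$. These operations conjugate the map. They preserve the differences of action between periodic orbits of the same rotation number. Ours will be given by formulas independent of $k$. Their results are therefore holomorphic in $k$ wherever the strip is not empty, and real for real $k$.

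\begin{prop}\label{newton}
Suppose that $|e^{im\alpha}-1|\ge d$ for $0<|m|<N$, that $K\eta\le d$, and that $\tau\ge r$. A Lagrangian of type $(\sigma,r,\eta)$ can be brought to type
\[
\big(\sigma-\tau-Cr,\ r/2,\ K\eta\,(e^{-N\tau/2}+\eta/d)\big),
\]
except that $a$ changes by $O(K\eta/d)$. The substitution is $O(K\eta/d)$.
\end{prop}
\dem
Let $\nabla f=f(\cdot+\alpha/2)-f(\cdot-\alpha/2)$, and let $[f]$ be the sum of the Fourier modes $|m|<N$ of $f$. Choose the constant $U_0$ so that $G=(U_0-U)/2a_0$ has mean zero, and solve $\nabla g=[G]$. Then $\nabla g=O(K\eta)$ and $g=O(K\eta/d)$. After the substitution, the formulas of Taylor and Cauchy show that the new $V$ is $O(K\eta^2)$, and that the new $U$ is $U_0-2a_0(G-[G])+O(K\eta^2/d)$.

Subtract $U_0\xi$ and the mean of $V$, and then $S(\theta')-S(\theta)$ with $\nabla S=[V]$. This replaces $V$ by $V-[V]$, and changes $U$ and $a$ by $O(K\eta^2/d)$. On the smaller strip, the modes $|m|\ge N$ gain a factor $Ke^{-N\tau}$.\fin

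Fix a large $C_0$ and put $r_n=r_*(q_1\cdots q_n)^{-C_0}$. Call $\Lc$ \emph{prepared at level $n$} if it is of type $(\sigma,r_n,r_n^{C_0}/q_{n+1})$. Call the level $n$ \emph{resonant} if $b_n\ge q_n^{-1/2}$. We shall always have $\log(1/r_n)\le q_n^{0.7}$ at the levels to be passed, and $\log(1/r_n)\le q_n^{0.35}$ at the resonant ones.

Let $\Lc$ be prepared at level $n-1$. Apply Proposition \ref{newton} repeatedly, with $N=1/d=q_n$ and $\tau=\max\big(r,2q_n^{-1}\log(1/q_n\eta)\big)$. Each application replaces $q_n\eta$ by $(q_n\eta)^{3/2}$. After $O(\log q_n)$ applications we have $\eta\le\exp(-Cq_n^{0.7})$, and the strip has lost
\begin{equation}\label{loss}
O(q_n^{-0.3}+r_{n-1}).
\end{equation}
If $n$ is not resonant, $\Lc$ is now prepared at level $n$. The sum of all the changes of $a$, and of all the substitutions and their derivatives, is as small as we please.

To describe resonant levels, define positive numbers $\phi_m$, $f_m$ by
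\[
\phi(z)=\sum_{m\ge1}\phi_mz^m,\qquad ze^{\phi(z)}=\sum_{m\ge1}f_mz^m,\qquad f_m=4\sin^2(m\alpha/2)\,\phi_m .
\]

\begin{prop}\label{res}
Let $n$ be resonant, $p/q=p_n/q_n$ and $\xi_0=\theta'-\theta-2\pi p/q$. At the cost of \eqref{loss}, a Lagrangian prepared at level $n-1$ can be written $V+U\xi_0+a\xi_0^2$ on a strip of width $\sigma$, where $V$ has period $2\pi/q$ and, with $E=e^{-q(\sigma-|\Im\theta|)}$,
\begin{equation}\label{form}
V(\theta+\pi p/q)=W\cos q\theta+O(E^2),\qquad U(\theta)=O(KE),\qquad |W|\le e^{-q\sigma}.
\end{equation}
The germ of $W$ at $k=0$ does not depend on the construction, and $W\sim 2f_q^*k^q/q$, with $f_q^*=f_q(1+o(1))$. If $w=-q^{-1}\log|W|$, the Lagrangian can then be prepared at level $n$ on the strip of width
\[
\min(w-2b_n,\ \sigma-b_n)-O(q^{-1/2}).
\]
\end{prop}
\dem
Put $Q=q_{n+1}$. First reach $\eta=\exp(-q^{0.4})$. As $|\omega-p/q|\le1/qQ$, we may expand in $\xi_0$ with the same bounds. In what follows $\nabla$ refers to $2\pi p/q$.

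Let $\mathcal E$ be the Euler--Lagrange expression along the sequence obtained by applying $\mathrm{id}+g$ to $\theta+2\pi jp/q$. Then
\[
\mathcal E=\mathcal E|_{g=0}-\nabla(2a_0\nabla g)+O(K\eta\|g\|+K\|g\|^2),\qquad \mathcal E|_{g=0}=O(K\eta).
\]
Since $\Re a_0\ge2/5$, the linear operator has an inverse of norm $O(q^2)$ on the functions with zero sum over each orbit of the rotation. The contraction principle gives such a function $g$, odd, for which $\mathcal E$ has period $2\pi/q$.

Make this substitution, and remove by a coboundary the modes of $V$ not divisible by $q$. The Euler--Lagrange expression is now
$(1+g')\mathcal E=V'(\cdot+\pi p/q)-\nabla U$.
Averaging over an orbit gives $\mathcal E=V'(\cdot+\pi p/q)$, hence $\nabla U=-g'\mathcal E$. After removal of the means, $V$ and the orbit average of $U$ are small, have period $2\pi/q$, and are therefore $O(E)$. So $U=O(KE)$. Let $2W$ be the difference of the values of $V(\cdot+\pi p/q)$ at $0$ and at $\pi/q$. Then $W$ differs from the first Fourier coefficient by $O(e^{-3q\sigma})$, and \eqref{form} follows.

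By evenness, $\theta=0$ and $\theta=\pi/q$ give two periodic orbits, and $2qW$ is the difference of their actions. For small $k$, apply the same reduction directly to $\Lc_k$. For $m<q$, the highest harmonic of order $k^m$ in $ig$ is $\phi_m^*k^me^{im\theta}$, the star meaning that $\omega$ is replaced by $p/q$. Hence $\mathcal E=-2f_q^*k^q\sin q\theta+O(k^{q+1})$. For small $k\ne0$ there are thus exactly two periodic orbits of this type near the unperturbed ones. Our coordinates always tend to the identity on the real circle as $k\to0$, so the germ of $W$ is always the same. The divisors of index less than $q$ change by a factor $1+O(q/Q)$, whence $f_q^*\sim f_q$.

On the strip of width $\min(w-2b_n,\sigma-b_n)$ we have $V=O(Q^{-2})$ and $U=O(K/Q)$. Returning to $\xi$, we get $\eta\le K/Q$. One application of Proposition \ref{newton}, with $N=1/d=q$ and $\tau=q^{-1/2}$, gives $\eta\le r_n^{C_0}/Q$.\fin

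Put $c=1/200$, and let $c_1>0$ be a small absolute constant, to be fixed before Proposition \ref{fine}. Start from $\Lc_k$ at a high level, with $r_*=1$, on the strip of width $\log(1/|k|)-C$. The subsequent levels $n_1<n_2<\cdots$ with $b_n\ge q_n^{-c_1}$ will be called \emph{steps}. Write
\[
\beta_j=b_{n_j},\qquad \epsilon_j=q_{n_j}^{-c}.
\]
We have $\sum\beta_j=\infty$. At the other resonant levels we use only $w\ge\sigma$, and lose $2b_n+O(q_n^{-1/2})$. The secondary losses between the steps $j$ and $j+1$ total less than $\epsilon_j$. So \eqref{form} holds at step $j$ with a width $\sigma_j(k)$ satisfying
\[
\sigma_1=\log(1/|k|)-C_1,\qquad \sigma_{j+1}=\min(w_j-2\beta_j,\ \sigma_j-\beta_j)-\epsilon_j,
\]
where $w_j$ is defined on $\Omega_j=\{\sigma_j>0\}$.

We use the variable $\zeta=\log k$, call $-\Re\zeta$ the \emph{depth}, and denote values at $k=0$ by $(-\infty)$. Put
\[
C_{j+1}=C_j+2\beta_j+\epsilon_j,\qquad u_j=\sigma_j+\Re\zeta+C_j,\qquad v_j=w_j+\Re\zeta+C_j .
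\]
Then $C_j=O(\log q_{n_j})$, $u_1=0$, $v_j\ge u_j$, and on $\Omega_j$
\begin{equation}\label{rec}
u_{j+1}=\min(v_j,\ u_j+\beta_j).
\end{equation}
The $u_j$ form an increasing sequence of continuous superharmonic functions of $k$, including at $k=0$. Moreover \emph{$u_{j+1}$ is harmonic wherever $u_{j+1}-u_j<\beta_j$}.

\begin{prop}\label{anchor}
We have $v_j(-\infty)\le C+\sum_{i<j}2\beta_i/q_{n_i}$. If $(b_n)$ is bounded, there is a number $Y$ such that $u_j(-\infty)\le Y$ for all $j$ and, for large $j$,
\[
v_j(\zeta)\ge Y-3\epsilon_j-|\Re\zeta|^{-c}
\]
on every sufficiently deep left half-plane contained in $\Omega_j$, the required depth being independent of $j$.
\end{prop}
\dem
Positivity gives $\phi_{m+m'+1}\ge\phi_m\phi_{m'}/8$ and $\phi_m\le f_{m+1}\le4\phi_{m+1}$. Writing $\Lambda_m=(m+1)^{-1}\log(\phi_m/8)$, we deduce, for $N>m$,
\begin{equation}\label{super}
N^{-1}\log f_N\ge\Lambda_m-C(1+|\Lambda_m|)\,m/N .
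\end{equation}
Let $B(t)$ be the sum of the $b_n$ over the resonant levels with $q_n\le t$. For $n$ resonant, put $e_n=q_n^{-1}\log f_{q_n}-2B(q_n-1)$. This is bounded above, because $w\ge\sigma$. For consecutive resonant levels $n<n'$, inequality \eqref{super} with $m=q_n$ gives $e_{n'}\ge e_n-q_n^{-1/2}-2b_n/q_n$. The first assertion follows.

Suppose $(b_n)$ bounded. Then $e_n$ has a limit $e_\infty$. Also $C_j-2B(q_{n_j}-1)$ is within $2\epsilon_j$ of a limit $C_\infty$. Put $Y=C_\infty-e_\infty$. Then $v_j(-\infty)\to Y$, so $u_j(-\infty)\le Y$.

Given $j$ and a depth $L$, let $t=\min(L,q_{n_j})$. Choose an integer $N\in[t^{1/10},t]$ such that no resonant denominator lies in $[N^{1/4},N^2]$. This is possible because each resonant denominator is followed by an exponentially larger one. The first denominator after $N$ is then at most $\exp(N^{1/2})$. Put $\Lambda=\max_{m\le N}\Lambda_m$. By \eqref{super},
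\begin{equation}\label{lam}
\Lambda=O(\log N),\qquad \Lambda-2B(N)\le e_\infty+CN^{-1/2}.
\end{equation}
We restart the construction from the series $\phi$, for $|k|\le e^{-N}$.

We have $\sum_{m\le N}f_me^{-m\Lambda}\le N^C$. Let $\tilde\phi$ be the truncation of $\phi$ at order $N/(2\log N)$. With $s=\lfloor\log N\rfloor$, the series $z\tilde\phi^s/s!$ is majorized by $\sum_{m\le N}f_mz^m$. Hence $\tilde\phi(e^{-\Lambda})=O(\log N)$. Replacing $\alpha$ by $\alpha+I$, with $|I|\le\exp(-N^{0.6})$, at most doubles the moduli of the coefficients. Put
\[
x(\theta,I)=\theta-i\tilde\phi(ke^{i\theta})+i\tilde\phi(ke^{-i\theta}),\qquad
2y(\theta,I)=x(\theta+\alpha+I,I)-x(\theta-\alpha-I,I),
\]
on the strip $|ke^{\pm i\theta}|\le\exp(-\Lambda-N^{-1/10})$. Call \emph{negligible} a quantity $O(\exp(-N^{0.7}))$, allowing further losses $O(N^{-1/10})$ of strip and constant factors in the range of $I$.

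The map $\Psi=(x,y)$ conjugates $(\theta,I)\mapsto(\theta+\alpha+I,I)$ to $T_k$, written with the momentum of $\Lc_k$, up to a negligible error. Indeed the truncation errors are controlled by Schwarz's lemma, and the terms mixing the two exponentials contain a factor $k^2$. The Jacobian $J$ of $\Psi$ is therefore almost invariant, so its modes $0<|m|\le N$ are negligible. The higher modes are negligible by analyticity. Its mean is $1$ up to mixed terms.

Replace $I$ by $\int_0^IJ\,dI$. Then $\Psi$ is symplectic, and has local inverses on balls of radius $\exp(-CN^{0.6})$. So $\Psi^{-1}T_k\Psi$ is negligibly close to the integrable map. Its Lagrangian differs from the pull-back of $\Lc_k$ by a coboundary and a multiple of $\xi$. It is even, and equals $\xi^2/2$ up to a negligible error. It is thus prepared at the last level with $q_n\le N$, with $r_*=\exp(-CN^{0.6})$.

Continue up to step $j$, using only $w\ge\sigma$ at the resonant levels. By Proposition \ref{res} we obtain the same function $w_j$. Hence, at depth $L$,
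\[
w_j+\Re\zeta\ge-\Lambda-2\big(B(q_{n_j}-1)-B(N)\big)-CN^{-1/10}.
\]
If the new strip becomes empty, this inequality follows from $w_j>0$. It remains to apply \eqref{lam}.\fin

The \emph{size} of a disc of the $\zeta$-plane is the ratio of its radius to the depth of its centre. All discs will have size at most $1/100$, and a \emph{Whitney disc} has size $1/100$. In a \emph{chain} of discs, two consecutive radii have ratio at most $2$, and the distance between the centres is at most the smaller radius.

Let $g\ge0$ be superharmonic on $10D$, with mean $m$ on the disc $D$ of radius $r$. We shall use freely three classical consequences of the Riesz decomposition (cf.\ \cite{R}).

$\bullet$ We have $m\le C\inf_{9D}g$.

$\bullet$ The Riesz mass of $9D$ is at most $Cm$.

$\bullet$ The points of $9D$ where $g>Am$ are covered by discs of total radius at most $Cr/A$.

For $j\le l$ we write $\osc_{j,l}(D)\le m$ if there is a harmonic $h\le u_j$ on $10D$ such that the mean of $u_l-h$ on $D$ is at most $m$.

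Let $\delta_1$ be the small constant fixed in the proof of Proposition \ref{split}, and let $\delta$ be much smaller. For $\gamma\le\beta_j$, a chain is \emph{$\gamma$-passable at step $j$} if the following two conditions hold.

$\bullet$ Each of its discs has $\osc_{j,j+1}\le\delta\gamma$.

$\bullet$ Its first disc $D$ has radius at least $10$, and $10D$ lies in a left half-plane of $\Omega_j$ on which $u_j\ge u_{j+1}(-\infty)-\delta\gamma$.

\begin{prop}\label{harnack}
Consider a $\gamma$-passable chain of $N$ discs, where $\delta$ may be replaced by $\sqrt\delta$. Let $f$ be a nonnegative superharmonic function of $k$, possibly infinite, defined near those points of the half-plane and of the discs $10D$ at which $u_{j+1}-u_j<\delta_1\gamma$. Then $f\le C^Nf(-\infty)$ on half of the last disc. The same inequality holds at some point of any given diameter of that disc where $u_{j+1}-h<\delta_1\gamma$.
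\end{prop}
\dem
Put $f=\infty$ where $u_{j+1}-u_j\ge\delta_1\gamma$. For $\eta>0$, the function
\[
g=\min\Big(1,\ \frac f\eta+\frac{u_{j+1}-h}{\delta_1\gamma}\Big)
\]
is superharmonic on $10D$, because it tends to $1$ at the boundary of that set. Suppose that $g=1$ on half of the next disc, or on a diameter of $D$. Then $g\ge1/C$ on $D$. The second term of the sum is less than $1/2C$ on most of $D$, so $f\ge\eta/2C$ there. Thus the median of $f$ grows at most by a constant factor from one disc to the next, and the last assertion follows in the same way.

For the first disc, argue in the $k$-plane, with $h$ the constant bound on the half-plane. If $g=1$ on half of that disc, the mean of $g$ on some circle centred at $k=0$ is at least $1/C$. Hence so is $g(-\infty)$.\fin

The next proposition concerns the semi-standard map, which is the limit of $T_k$ as $k\to0$ in the variable $\log k\pm ix$. It will show that the separatrices of this limit are split at every resonance. We write $\Delta_qF_n=F_{n+q}-F_n$.

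\begin{prop}\label{semi}
Let $R\ge q$ be large and $T=\exp(R^{20})$. There is no sequence satisfying
\[
X_{n+1}-2X_n+X_{n-1}=-e^{X_n},\qquad X_{-n}=\overline{X_n},
\]
such that $F_n=e^{X_n}$ satisfies $F_0\le1$, $|F_q-F_0|\ge R^{-3}$ and, for $|n|\le T$,
\[
|F_n|\ge1/T,\qquad |\Delta_q^sF_n|\le C(1+|n|/q)^{-s}\quad(0\le s\le4).
\]
\end{prop}
\dem
Suppose that the matrix $(F_{a-b})_{0\le a,b\le n}$ is positive semidefinite, as it is for $n=0$. Summation by parts shows that $(X_{a-b})_{0\le a,b\le n+1}$ is positive semidefinite on the vectors of sum zero. By Schoenberg's theorem (cf.\ \cite{BCR}), its entrywise exponential is positive semidefinite. By induction, $F$ is the Fourier transform of a positive measure $\mu$ on the circle.

Minus the second difference of $X-F/4$ is the transform of $\cos^2(\theta/2)\,\mu$. The same argument shows that $\exp\big(X-(F-F_0)/4\big)$ is the transform of a positive measure $\mu_1$, of mass $F_0$. So, for every $p$,
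\begin{equation}\label{conv}
\mu=e^{-F_0/4}\,\mu_1*\sum_{m\ge0}\frac{\mu^{*m}}{4^mm!}\ \ge\ \frac{\mu_1*\mu^{*p}}{e\,4^p\,p!}.
\end{equation}

Let $\chi$ be smooth, even, positive definite, supported in $[-\frac12,\frac12]$, with $\chi(0)=1$. The function $g$ with Fourier coefficients $\chi(n/T)F_n$ is nonnegative. The bounds on the differences show that $|1-e^{iq\theta}|^4g$ is $Cq^2$-Lipschitz. By H\"older's inequality, its mean is at least $|F_q-F_0|^4-O(q/T)$. Hence $g\ge R^{-13}$ on an interval of length $R^{-15}$.

Take $p=\lceil R^{16}\rceil$. Then $g^{*p}\ge\exp(-R^{17})$ everywhere, and \eqref{conv} gives
\[
\sum_n\chi(n/T)^pF_n\ge\exp(-R^{18}).
\]
But two summations by parts, in which only $\Re X_n=O(\log T)$ contributes, show that this sum is $O(p^2T^{-1}\log T)$. This is a contradiction.\fin

\begin{prop}\label{split}
Let $j$ be large, $q=q_{n_j}$ and $q^{-1/2}\le\gamma\le\beta_j/10$. Consider a $\gamma$-passable chain of $O(\log q)$ discs at step $j$, whose half-plane and enlarged discs lie in $\{\sigma_j>\gamma/2\}$. Suppose that its last disc has radius $\gamma/100$ and a real centre $z$, and that its minorant $h$ is the constant $C_j+z+3\gamma/2$. Then, for some real $\zeta$ in that disc, $T_k$ has no invariant circle of rotation number $\omega$.
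\end{prop}
\dem
Put $M=e^{\gamma q}$, $R=\lfloor M^{1/1000}\rfloor$ and $Q=q_{n_j+1}\ge M^{10}$. The numbers $q$ and $K$ are $M^{o(1)}$. We work on the set
\[
G=\{\sigma_j>\gamma/2,\ \ w_j-\sigma_j<\delta_1\gamma\}.
\]

\smallskip
\emph{Reduction to the pendulum.} Let $\bar a$ be the mean of $1/2a_0$, let $\pm$ be the sign of $q\omega-p$, and let $\nu\in\{0,\pi\}$. Put
\[
\psi=\pm q\theta+\nu,\qquad P=\pm q^2\bar aI,\qquad \kappa=-e^{i\nu}q^4\bar aW,
\]
\[
\Dc(s)=\{|P|<s,\ |\kappa|e^{|\Im\psi|}<s^2\}\qquad(2|\kappa|^{1/2}\le s\le R^{-1/2}).
\]
On $\Dc(s)$ we have $E\le M^{\delta_1}s^2$ in \eqref{form}. Up to factors $M^{C\delta_1}$ in the errors, one iterate gives
\[
\xi_0=I/2a_0+O(s^2),\qquad I'-I=V'-\tfrac12I^2(1/2a_0)'+O(s^3).
\]
Summing over $q$ iterates replaces $1/2a_0$ by its orbit average $\bar a+O(s^2)$. We fix $\delta_1$ so small that the $q$-th iterate, translated by $-2\pi p$, is
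\[
\Tc(\psi,P)=\big(\psi+P+O(s^{1.9}),\ P+\kappa\sin\psi+O(s^{2.9})\big).
\]
Its action $S$ satisfies $\Tc^*(P\,d\psi)-P\,d\psi=dS$. The fixed points near $(2\pi l,0)$ form one periodic orbit of $T_k$, and we normalize $S$ to vanish there. Then $S=\frac12P^2+\kappa(1-\cos\psi)+O(s^{2.9})$.

Put
\[
\Delta=\Tc^*-1,\qquad \ell_N=\sum_{n=1}^N\frac{(-\Delta)^{n-1}}n,\qquad H_N=P\,\ell_N\Delta\psi-\ell_NS .
\]
The function $H_N$ is holomorphic in $k$, has period $2\pi q$ in $\psi$, and vanishes at these fixed points. On $\Dc(s)$, for $N'\le N\le Cs^{-1/2}$,
\begin{equation}\label{ham}
\begin{gathered}
H_N=\tfrac12P^2-\kappa(1-\cos\psi)+O(s^{2.9}),\\
H_N-H_{N'}=O(s^{N'/3}),\qquad \Delta H_N=O(s^{N/3}).
\end{gathered}
\end{equation}
Indeed, in the variables $(\psi,P/s)$ the map is $O(s)$-close to the identity, so $\Delta^n$ has norm at most $(Cns)^n$ from $\Dc(2s)$ to $\Dc(s)$. This gives the first two estimates. For the third, let $Z$ be the vector field $\ell_N\Delta(\mathrm{id})$. Replace $\Tc$ by $\mathrm{id}+\mu(\Tc-\mathrm{id})$. As a formal series in $\mu$, $\log\Tc^*$ is a vector field commuting with $\Tc$. So $\Tc^*Z-Z$ and $ZS-\ell_N\Delta S$ vanish to order $N+1$ in $\mu$. They are bounded for $|\mu|\le1/CNs$, hence are $O((CNs)^N)$ at $\mu=1$. Up to such errors, $\Delta H_N=dS(Z)-\ell_N\Delta S=0$. We put $H=H_{10^6}$ and $H^*=H_{R^{30}}$.

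The separatrix of the pendulum is given by
\[
P_0(t)=\frac{-2i\sqrt\kappa}{\sinh(\sqrt\kappa\,t)},\qquad 4\kappa\sin^2(\psi_0/2)=P_0^2,\qquad \dot\psi_0=P_0 .
\]
Here $t$ starts in the sector $|\Re t|<-\Im t$, with $-\Im t>R/2$, and we take $\Im\psi_0(-iR)>0$. Write a nearby point as $(\psi_0(t),P)$, and let $s=|P_0(t)|$, which is comparable to $1/|t|$. If $H=O(s^{2.9})$, then $P=P_0(t)+O(s^{1.9})$, and $\Tc$ increases $t$ by $1+O(s^{0.9})$.

By induction, suppose that $|t|\le N_*\le M^2$ and that initially $|H|\le N_*^{-3}$. Then, for $0\le n\le N_*$,
\begin{equation}\label{track}
t_n=t+n+O(|t+n|^{0.1}),\qquad H\circ\Tc^n-H=O(M^{-300}).
\end{equation}
This holds if $N_*|\kappa|^{1/2}$ is small. For $\kappa>0$ it also holds if $N_*=O(\kappa^{-1/2})$ and $-\Im t<2\kappa^{-1/2}$.

Take $t=-iR$ and $m=R^{60}$. By \eqref{ham}, \eqref{track} and Rouch\'e's theorem, $H^*\circ\Tc^m$ has a unique zero $P^+$ near $P_0(t)$ in $\{|H|<m^{-3}\}$. The same construction for $\Tc^{-1}$ gives $P^-$. Let $\Theta_\nu(k)\le1$ be the maximum of $|P^+-P^-|$ over the $q$ determinations of $\psi_0(-iR)$ modulo $2\pi q$. Then
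\[
f=-\log(\Theta_0\Theta_\pi)
\]
is nonnegative and superharmonic on $G$.

\smallskip
\emph{A circle makes $f$ large.} Let $k\in G$ be real, with $|W|\ge M^{-2}$, and suppose that the circle exists. Choose $\nu$ so that $\kappa>0$. In the variables $(\psi,P/\sqrt\kappa)$, the iterate of $\Tc$ of order $\lfloor\kappa^{-1/2}\rfloor$ is $o(1)$-close to the time-one map of the pendulum on compact complex sets. The fixed points $\psi\approx2\pi l$ are thus hyperbolic, with local manifolds close to those of the pendulum. On these manifolds $H=O(M^{-200})$, by \eqref{ham}. We treat the cell $[0,2\pi]$; the others are similar.

Let $\Sigma$ be the above sector, cut at $-\Im t=2\kappa^{-1/2}$. For $t\in\Sigma$, the orbit \eqref{track} arrives near $\psi=2\pi$ after $A\kappa^{-1/2}$ iterates, $A$ being a large constant. Subtract from the value of $H$ there its value at the point of the local stable manifold with the same $\psi$. Rouch\'e's theorem, applied to this difference, gives a holomorphic function $P^s(t)$ such that $(\psi_0(t),P^s(t))$ lies on the stable manifold. Define $P^u(t)$ in the same way, with $\Tc^{-1}$ and the fixed point $0$. Summing $\Delta H^*$ along the stable orbit from time $m$ on, we get
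\[
|P^s(-iR)-P^+|\le\exp(-2R^{30}/3),
\]
and likewise for $P^u$ and $P^-$.

By the twist property, a point lying below the circle never overtakes the point of the circle above it, and symmetrically. On the circle, $\Tc$ increases $\psi$, and it needs at least $Q$ iterates to advance by $2\pi q$. Comparison with the points $P=\pm C\sqrt\kappa$ shows that $|P|\le C\sqrt\kappa$ on the whole circle. A suitable translate of an iterate $T_k^n$, $n<q$, therefore shifts $\psi$ by $2\pi+o(1)$ on the circle. Comparing rotation numbers, we see that an orbit of $\Tc$ on the circle needs at least $Q/2q$ iterates to advance by that amount, in either direction of time.

Start on the circle with $\psi\in[\pi/2,\pi/2+1/10]$. The orbit is monotone and slow, so comparison with the pendulum shows that it starts $o(1)$-close to the upper separatrix, in the scaled variables. It then spends all but $O(\kappa^{-1/2})$ of these $Q/2q$ iterates near the next hyperbolic point, and the same holds backwards. By hyperbolicity,
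\[
|P^s-P^u|\le\exp(-\sqrt\kappa\,Q/Cq)
\]
on the corresponding segment of $\Sigma$. The harmonic measure of this segment, seen from $-iR$, is at least $\kappa$. The two-constants theorem gives $|P^s-P^u|\le e^{-M}$ at $-iR$. Hence $f(k)\ge R^{30}/2$.

\smallskip
\emph{The value at $k=0$.} We claim that $\Theta_\nu\ge\exp(-R^{25})$ for all small $k>0$. Otherwise, let $k\to0$ along a sequence of exceptions. As $W>0$, one determination of $\psi_0(-iR)$ corresponds to a purely imaginary $\theta$. The involution $(\theta,I)\mapsto(-\bar\theta,\bar I)$ reverses the map. For this determination, therefore, $P^-=\overline{P^+}$.

Start from the point with $P=\Re P^+$. Its orbit satisfies $x_{-n}=-\overline{x_n}$. By Cauchy's estimate, $|H^*|\le\exp(-R^{25}/2)$ after $m$ iterates of $\Tc$. From then on we follow the orbit with $H^*$ in place of $H$. This extends the first estimate of \eqref{track} to $n\le2\exp(R^{20})$.

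Put $X_n=\log k\mp ix_n$. Along a subsequence, $X$ tends to a symmetric solution of the equation of Proposition \ref{semi}. We check the hypotheses of that proposition.

$\bullet$ We have $|F|\le1$ on all our strips. The bound on the norm of $\Delta^s$ gives the bounds on $\Delta_q^sF_n$.

$\bullet$ The quantity $|\kappa|e^{\Im\psi}$ is comparable to $|t|^{-2}$, and $q^{-1}\log f_q=O(\log q)$. So $|F_n|\ge q^{-C}(R+|n|)^{-2/q}$.

$\bullet$ The first iterate of $\Tc$ moves $\theta$ by about $2/qR$. So $|F_q-F_0|\ge F_0/qR\ge R^{-3}$.

This contradiction proves the claim. Hence $f(-\infty)\le2R^{25}$.

\smallskip
Proposition \ref{harnack} now gives a real point of the last disc where $f\le q^CR^{25}$ and $u_{j+1}-h<\delta_1\gamma$. There $w_j\le2\gamma$, so $|W|\ge M^{-2}$, and the circle cannot exist.\fin

This proves the theorem when $(b_n)$ is unbounded. Choose $j$ so that $\beta_j$ is large and exceeds all its predecessors, and put $\gamma=\beta_j/10$. By Proposition \ref{anchor}, $u_{j+1}(-\infty)=o(\gamma)$. Since $u_j\ge0$, the single disc of centre $-C_j-3\gamma/2$ and radius $\gamma/100$, with $h=0$, satisfies the hypotheses of Proposition \ref{split}.

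\medskip

From now on $(b_n)$ is bounded. The difficulty is that $\beta_j$ may be far smaller than the errors left by the earlier steps. We shall use each step to extend the region in which all later increments of $u$ are negligible.

Put $\rho_j=\epsilon_j^{c_2}$ and $L_j=\rho_j^{-1/c}$, where the absolute constant $c_2$ is fixed in the next proof. Take $c_1=c^2c_2/1000$. Then
\[
\beta_j\ge\rho_j^{c/1000},\qquad \rho_{j+1}\le\exp(-\rho_j^{-3}).
\]
The \emph{length} $|J|$ of a set $J$ of steps is $\sum_{j\in J}\beta_j$.

For some large $j_0$, let $d_{j_0}=Y$ and $d_{j+1}=\max(d_j-\beta_j,3\epsilon_j)$. By \eqref{rec} and Proposition \ref{anchor},
\begin{equation}\label{deep}
u_j\ge Y-d_j-|\Re\zeta|^{-c}
\end{equation}
on deep half-planes of the domain. As $u_l(-\infty)\le Y$, a Whitney disc of depth $L$ in such a half-plane has $\osc_{j,l}\le C(d_j+L^{-c})$.

Call the step $j$ \emph{ready} if $d_j\le\delta^2\beta_j$. Any other step lowers $d$ by at least $\delta^2\beta_j-3\epsilon_j$. So there are infinitely many ready steps. After a ready step $i$ we have $d_j\le3\epsilon_i$, and the steps which are not ready have total length $O(\epsilon_i)$.

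A \emph{fine chain} at a ready step $j$ is a chain of at most $\rho_j^{-2}$ discs of size $\rho_j$, starting at depth at least $2L_j$, such that
\[
\sum_D\osc_{j+1,l}(D)\le\rho_j^{1/2}\qquad(l>j).
\]
Assertions about a later $u_l$ are meant for those $l$ whose domain contains the half-planes and enlarged discs used in the construction. This will be verified in Proposition \ref{last}. A \emph{target} in a disc is a continuum in it whose diameter is at least a tenth of the radius.

\begin{prop}\label{fine}
Let $j$ be ready. Consider a $\beta_j$-passable chain at step $j$, starting with a Whitney disc and having at most $100\log(1/\rho_j)$ discs, all of size at least $\rho_j^{1/4}$. Then $u_l-u_{j+1}\le\rho_j^3$ on half of its last disc, for all $l>j$. Moreover, every target in that disc is the end of a fine chain at step $j$, lying in the half-plane and the discs $6D$.
\end{prop}
\dem
The function $u_l-u_{j+1}$ is superharmonic where $u_{j+1}-u_j<\beta_j$, and its value at $k=0$ is at most $3\epsilon_j$. We apply Proposition \ref{harnack} to it, always with $O(\log(1/\rho_j))$ discs. We choose $c_2$ so small that the resulting bound is at most $\rho_j^3$. This gives the first assertion.

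Prolong the chain to the left by Whitney discs, to depth $3L_j$. For consecutive discs $D$, $D'$, join a random point of $2D$ to a random point of $2D'$. Call the segment \emph{good} if the following two conditions hold.

$\bullet$ On the segment, $u_{j+1}-h\le\delta^{2/3}\beta_j$.

$\bullet$ The Riesz masses of $u_{j+1}$ in the tenfold enlargements of a chain of discs of size $\rho_j$ along it total at most $\rho_j^{0.6}$.

The first condition fails with probability $O(\delta^{1/3})$, by the covering property. The expectation of the sum in the second is $O(\rho_j^{3/4})$. A random segment in the doubled last disc meets the target with probability at least $1/C$. We can therefore choose the vertices backwards, always among the points from which most continuations are good. We obtain a polygon of good segments ending on the target.

Discs centred on this polygon, down to size $\rho_j$, have $\osc_{j,j+1}\le\sqrt\delta\,\beta_j$. So $u_l-u_{j+1}\le\rho_j^3$ on half of each disc of size $\rho_j$ along the polygon. Take for $h$ the greatest harmonic minorant of $u_{j+1}$ in the enlarged disc. We find that $\osc_{j+1,l}$ is at most $C$ times the sum of $\rho_j^3$ and of the Riesz mass. It remains to add these bounds.\fin

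We shall use two remarks. First, suppose that $\osc_{j,l}(D)\le m$, and that a fine chain meets $D$ and leaves $2D$. The polygon of its centres contains a point of $2D$ where $u_l-h\le Cm$. Discs around this point, with radii in geometric progression, have $\osc_{j,l}\le Cm$. They form a \emph{junction} between $D$ and the chain.

Secondly, given a fine chain at step $i$, call a later step $j$ \emph{large} if $\beta_j\ge\rho_i^{1/4}$. Such a step is ready. The fine chain, preceded by a Whitney disc of depth $L_i$ and a junction, has oscillations $O(\rho_i^{1/2})$. It is therefore passable at step $j$, and it has fewer than $\log(1/\rho_j)$ discs.

\begin{prop}\label{transport}
There is an absolute constant $A$ with the following property. Let $D_1,\dots,D_N$ be a chain, with $N\le\rho_i^{-2}$, sizes at least $\rho_i^{1/4}$ and depths at most $L_i/2$. Suppose that a fine chain at step $i$ meets $D_1$. Let $J$ be a finite set of steps after $i$ such that
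\[
\osc_{\min J,\,\max J+1}(D_n)\le m_n,\qquad \rho_i^{1/5}\le m_n\le1,\qquad |J|\ge A\sum m_n .
\]
Then every target in $D_N$ is the end of a fine chain at some step of $J$.
\end{prop}
\dem
We argue by induction on the number of elements of $J$, using the steps of $J$ in increasing order.

\smallskip
\emph{Renewal.} Suppose that the current fine chain belongs to step $i'$. Suppose also that the next steps at our disposal, up to a total length $\rho_{i'}^{1/5}$, are not large. We claim that one of them carries a fine chain ending on any prescribed target in a doubled disc of the current chain.

A ready step $j$ occurs among them within length $O(\epsilon_{i'})$. By \eqref{deep} and Proposition \ref{fine}, a fine chain at step $j$ meets a Whitney disc of depth $L_{i'}+\beta_j^{-2/c}$. From there, follow Whitney discs to depth $L_{i'}$, then a junction, then the current chain. After step $j$, the oscillations of these discs total $O(\rho_{i'}^{1/2})$, even when each is raised to at least $\rho_j^{1/5}$. The induction hypothesis, applied to the remaining steps of this group, proves the claim.

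\smallskip
\emph{Crossing a disc.} Suppose that the current chain meets $D_n$, of radius $r$, and write $m=m_n$. We must reach a target $\Gamma$ in $D_n\cap D_{n+1}$, or the given one if $n=N$. Examine the next steps until their length reaches $A'm$, where $A'$ is a large constant.

Suppose first that one of them has $\beta_j\ge m/\delta^2$. This step is large. Let $n'$ be the first index after $n$ with $m_{n'}>\delta^2\beta_j$. The current chain, a junction and $D_n,\dots,D_{n'-1}$ form a passable chain. Proposition \ref{fine} takes us to $D_{n'}$, or to the end if there is no such index. We charge the length $\beta_j<m_{n'}/\delta^2$ to $D_{n'}$.

Otherwise the steps examined have length at most $(A'+\delta^{-2})m$. Choose a random \emph{track}, made of a circle concentric with $D_n$, of radius between $2r$ and $3r$, and of a chord meeting $\Gamma$. Let $\mu_j$ be the Riesz measure of $u_j$; then $\mu_j(9D_n)\le Cm$. For a large constant $A''$ and $\Lambda=A''m/r$, consider the condition
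\begin{equation}\label{reg}
\mu_j(B(z,t))\le\Lambda t\qquad(z\text{ on the track},\ t\le r).
\end{equation}
By Vitali's lemma, the points $z$ at which it fails are covered by discs of total radius $O(r/A'')$. So, for each $j$, it holds with probability at least $1/2$. Fix a track for which it holds on steps making up at least half of the length, and use only those steps.

The current chain meets the track at a point $z$, in one of its discs $D_*$. Let $j$ be a large step and $t=\delta^2\beta_j/\Lambda$. Consider the discs centred at $z$ whose radii increase from that of $D_*$ to $t$. On $D_*$ the mean of $u_{j+1}-u_j$ is at most $\rho_{i'}^{1/2}$. By \eqref{reg}, the mean on $D_*$ of the Green potential of $\mu_j$ in each enlarged disc is $O(\Lambda t)$. These discs thus have $\osc_{j,j+1}\le\delta\beta_j$. By Proposition \ref{fine}, we advance by at least $t/2$ along the track, or else reach $\Gamma$.

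If no large step comes within length $\rho_{i'}^{1/5}$, we renew the chain, aiming at an arc of the track in $2D_*$. In all, the renewals and the waiting use a length $O(\rho_i^{1/5})=O(m)$, and they set us back by $o(r)$. The large steps use a length $O(\Lambda r/\delta^2)=O(m)$ before $\Gamma$ is reached. This is less than $A'm/2$ if $A'$ is large.

Each disc is charged at most $(A'+2\delta^{-2})m_n$, which proves the proposition.\fin

The new chains stay in deep half-planes, in the discs $8D_n$, and within $O(\rho_i)$, in size, of the original chain.

In view of Proposition \ref{split}, the following statement completes the proof of the theorem.

\begin{prop}\label{last}
There are chains satisfying the hypotheses of Proposition \ref{split} whose last disc is arbitrarily deep.
\end{prop}
\dem
Let $\lambda$ be a very small constant. Put
\[
\varphi(\zeta)=\min(2|\Im\zeta|+\Re\zeta^2,\ 1)\quad(|\zeta|<1),\qquad \varphi(\zeta)=1\quad(|\zeta|\ge1).
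\]
This function is $4$-Lipschitz, superharmonic off the real axis, and at least $\min(|\zeta|^2,1)$. For real $x$, let $D_x(r)=B(x-r,r/100)$.

A \emph{state} consists of steps $i\le l$ with $i$ ready, a real point $x$, and a $\lambda$-Lipschitz function $\Pi$, superharmonic off the real axis, with the following four properties.

(a) The minimum of $u_{l+1}+\Pi$ on $\Omega_l$ is attained at $x$.

(b) We have $\sigma_{l+1}(x)\ge\beta_i$.

(c) A fine chain at step $i$ ends in the central half of $D_x(\rho_i^{1/40})$.

(d) For $j>l$, we have $u_j\le u_{l+1}(x)+\rho_i^{1/10}$ somewhere in $B(x,\rho_i^{1/10})$.

Given (a) and (b), properties (c) and (d) follow from Proposition \ref{fine} once we have a suitable passable chain at step $i$. It must run through the discs $D_x(r)$ down to $r=\rho_i^{1/40}$, and then through discs centred at $x$ down to radius $\rho_i^{1/10}$. For (d), we also use that (a) gives $u_{i+1}\le u_{l+1}\le u_{l+1}(x)+C\lambda r$ on three quarters of $B(x,r)$.

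\smallskip
\emph{A first state.} Take a late ready step $i=l$, and put $L=\rho_i^{-1/100}$, which is much larger than $C_{i+1}$. Let $\Pi=(Y+2)\,\varphi(10(\zeta+L)/L)$. The minimum of $u_{i+1}+\Pi$ is at most $Y+O(1/L)$, so it is attained inside $B(-L,L/10)$. By the minimum principle it is attained at a real point $x$. By \eqref{deep}, the required discs, preceded by Whitney discs, are passable.

\smallskip
\emph{The domains.} Given a state, we have $u_j\ge u_{l+1}(x)-\lambda|\zeta-x|$ on $\Omega_j$ for $j>l$. Since $\sigma_j$ tends to $0$ at the boundary of $\Omega_j$, a connectedness argument shows that $\Omega_j$ contains the set where
\[
\sigma_{l+1}(x)-(C_j-C_{l+1})+\Re(x-\zeta)-\lambda|\zeta-x|>0 .
\]
Put $R=\rho_i^{1/40}$, and let $J$ be the shortest run of steps after $l$ with $|J|\ge R$. By (b), for $j\in J$ the domain $\Omega_j$ contains $B(x,\beta_i/4)$ and the cone $|\Im\zeta|<\Re(x-\zeta)$. As $u_j\ge0$, it also contains the half-plane of depth $2L$.

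All our fine chains are built from discs of this half-plane and from discs $D_x(r)$, where $x$ is the point of the state in question and $r$ is at least the value of $R$ for that state. The later displacements of $x$ and of the chains will be $o(r)$. So everything needed for (c) and (d) lies in these domains.

\smallskip
\emph{The next point.} Put $\Pi'=\Pi+\rho_i^{1/80}R\,\varphi((\zeta-x)/R)$. The added Lipschitz constants are summable over the states, so they never bring the total above $\lambda$. Minimize
\[
u_{j+1}(\zeta)+\Pi'(\zeta)-\lambda(\beta_{l+1}+\dots+\beta_j)
\]
over $j\in J$ and $\zeta\in\Omega_j$. By (a) and (d), for each $j$ the minimum of $u_{j+1}+\Pi'$ exceeds the minimum in (a) by $O(\rho_i^{1/10})$. It is attained at distance $O(R\rho_i^{1/32})$ from $x$, and at a real point by the minimum principle.

Let $(x',l')$ be a minimizer, and put $\tau_j=\beta_j+\dots+\beta_{l'}$. Then $\tau_{l+1}\ge R/2$. Minimality gives, for $l<j\le l'$,
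\begin{equation}\label{cone}
u_j(\zeta)\ge u_{l'+1}(x')-\min(\lambda\tau_j,\,C\rho_i^{1/10})-\lambda|\zeta-x'| .
\end{equation}
For $r\le R$, the discs $D_{x'}(r)$ and $B(x',r)$ therefore satisfy
\begin{equation}\label{osc}
\osc_{j,l'+1}\le C\lambda r+C\min(\lambda\tau_j,\rho_i^{1/10}).
\end{equation}

\smallskip
\emph{The descent.} Let $\tau$ be the length of the steps up to $l'$ which we have not yet examined. Suppose that the current fine chain meets $D_{x'}(\min(\tau,R))$. Initially $\tau=\tau_{l+1}$, and this holds by (c), after shortening or applying the argument below from $D_{x'}(R)$. Examine the next steps until their length reaches $\tau/2$.

If all are shorter than $\tau/100$, the remaining length $\tau'$ is between $0.49\tau$ and $\tau/2$. By \eqref{osc} and the smallness of $\lambda$, Proposition \ref{transport} carries the chain through a bounded number of discs to $D_{x'}(\tau')$. The new chain belongs to a step $j$ with $\beta_j\le\tau/100$, so $\rho_j^{1/5}=o(\tau')$, and we can repeat.

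As $\tau\ge\beta_{l'}$, we eventually examine a step $i'$ with $\beta_{i'}\ge\tau/100$. This step is large. By \eqref{osc}, the current chain can be prolonged, through a junction and discs $D_{x'}(r)$ and $B(x',r)$ as small as required, to a passable chain at step $i'$. If $\sigma_{l'+1}(x')\ge\beta_{i'}$, then $(i',l',x',\Pi')$ is a new state.

\smallskip
\emph{The end.} We cannot obtain new states for ever. Indeed $x$ and $u_{l+1}(x)$ change by summable amounts while $C_{l+1}\to\infty$, which contradicts (b). So at some point $\sigma_{l'+1}(x')<\beta_{i'}$. Put
\[
\sigma^*=u_{l'+1}(x')-x'-C_{i'},\qquad \gamma=\min(\beta_{i'},\sigma^*)/10 .
\]
Then $\beta_i/2\le\sigma^*\le301\beta_{i'}$, so $\sigma^*\le C\gamma$. Either $\tau\le C\gamma$ or $\gamma\ge\beta_i/20$. In both cases \eqref{osc} shows that the chain is $\gamma$-passable at step $i'$, up to the disc $B(x',\gamma/100)$.

By \eqref{cone}, a constant $h=u_{l'+1}(x')-C\lambda\gamma$ is a minorant of $u_{i'}$ within distance $2\sigma^*$ of $x'$. Define the real number $z$ by $h=C_{i'}+z+3\gamma/2$. Join $x'$ to $z$ by a bounded number of discs of radius $\gamma/100$ centred on the real axis. The function $u_{i'+1}-h$ is nonnegative and superharmonic near them, and is at most $C\lambda\gamma$ at $x'$. As $\lambda$ is small, these discs are $\gamma$-passable.

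By \eqref{cone} again, the whole chain lies in $\{\sigma_{i'}>\gamma/2\}$. It has $O(\log q_{n_{i'}})$ discs, and $\gamma\ge q_{n_{i'}}^{-1/2}$. Its last disc has depth at least $L/2$, and $L$ is arbitrarily large.\fin

The theorem determines exactly where $k_c$ vanishes. It does not say that a non-Brjuno circle is absent for every $k>0$, and it gives no asymptotic formula for $k_c$. Nor does it decide whether $k_c$ is largest at the golden section, where $\Phi$ is smallest.

\begin{thebibliography}{99}
\footnotesize
\bibitem{BM} M. Balazard and B. Martin, \emph{Sur le minimum de la fonction de Brjuno}, arXiv preprint (2020).
\bibitem{BCR} C. Berg, J. P. R. Christensen and P. Ressel, \emph{Harmonic analysis on semigroups}, Springer, 1984.
\bibitem{BG} A. Berretti and G. Gentile, \emph{Bryuno function and the standard map}, Comm. Math. Phys. 220 (2001).
\bibitem{BG2} A. Berretti and G. Gentile, \emph{Scaling of the critical function for the standard map: some numerical results}, arXiv:math/0305220.
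\bibitem{B} A. Bounemoura, \emph{Some remarks on the optimality of the Bruno--R\"ussmann condition}, Bull. Soc. Math. France 147 (2019).
\bibitem{D} A. M. Davie, \emph{The critical function for the semistandard map}, Nonlinearity 7 (1994).
\bibitem{F} G. Forni, \emph{Analytic destruction of invariant circles}, Ergodic Theory Dynam. Systems 14 (1994).
\bibitem{Ge} V. Gelfreich, \emph{A proof of the exponentially small transversality of the separatrices for the standard map}, Comm. Math. Phys. 201 (1999).
\bibitem{GV} V. Gelfreich and A. Vieiro, \emph{On exponentially accurate approximation of a near the identity map by an autonomous flow}, arXiv:2411.03188.
\bibitem{G} G. Gentile, \emph{Invariant curves for exact symplectic twist maps of the cylinder with Bryuno rotation numbers}, Nonlinearity 28 (2015).
\bibitem{L} V. F. Lazutkin, \emph{Analytic integrals of a semistandard mapping, and separatrix splitting}, Leningrad Math. J. 1 (1990).
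\bibitem{LM} M. Levi and J. Moser, \emph{A Lagrangian proof of the invariant curve theorem for twist mappings}, Proc. Sympos. Pure Math. 69 (2001).
\bibitem{MS} S. Marmi and J. Stark, \emph{On the standard map critical function}, Nonlinearity 5 (1992).
\bibitem{M} J. N. Mather, \emph{Destruction of invariant circles}, Ergodic Theory Dynam. Systems 8$^*$ (1988).
\bibitem{PM} R. P\'erez-Marco, \emph{Total convergence or general divergence in small divisors}, Comm. Math. Phys. 223 (2001).
\bibitem{R} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.
\bibitem{S} Yu. B. Suris, \emph{On the complex separatrices of some standard-like maps}, Nonlinearity 7 (1994).
\bibitem{Y} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).
\end{thebibliography}

\end{document}
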